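\documentclass[10pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\ZZZ}{\mathbb{Z}}
\newcommand{\RRR}{\mathbb{R}}
\newcommand{\TTT}{\mathbb{T}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\SSS}{\mathcal{S}}
\newcommand{\MM}{\mathfrak{M}}
\newcommand{\eps}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\la}{\lambda}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\prova}{\noindent{\it Proof. }}
\newcommand{\EP}{\hfill\rule{2mm}{2mm}\medskip}

\begin{document}

\title{\bf Mass renormalisation and forced vibrations\\
of the nonlinear string for almost every period}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the cubic wave equation on an interval, with Dirichlet boundary conditions and a time-periodic forcing of arbitrary size. For almost every value of the period we construct uncountably many continuous periodic weak solutions. The self-energy is resummed into the propagators and the renormalised mass is kept fixed. The resulting counterterm is then removed by adding waves of higher and higher frequency.
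\end{abstract}

\section{Introduction}

Consider the nonlinear wave equation
\begin{equation}
u_{tt}-u_{xx}+\mu u+\sigma u^{3}=f(t,x),\qquad u(t,0)=u(t,\pi)=0,
\label{eq:wave}
\end{equation}
where $\mu\in\RRR$, $\sigma=\pm1$, and $f$ is real and periodic in time with period $T$. We look for solutions with the same period. By a \textit{weak solution} we mean a continuous $T$-periodic function $u$, vanishing at $x=0,\pi$, such that
\[
\int_{0}^{T}\!\!\int_{0}^{\pi}\left[u(\varphi_{tt}-\varphi_{xx})+(\mu u+\sigma u^{3}-f)\varphi\right]{\rm d}x\,{\rm d}t=0
\]
for all $T$-periodic $C^{2}$ functions $\varphi$ vanishing at $x=0,\pi$.

What is known depends on the arithmetic of $T$. If $T/\pi$ is rational, the spectrum of $\partial_{t}^{2}-\partial_{x}^{2}$ is discrete and global variational methods apply. For $\mu=0$ they give nontrivial free vibrations, by the work of Rabinowitz \cite{R} and of Brezis, Coron and Nirenberg \cite{BCN}. Tanaka \cite{T} obtained infinitely many weak solutions, in $L^{4}$, for any $f$, however large.

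For irrational $T/\pi$ small divisors appear. When the partial quotients of $T/\pi$ are bounded, the spectrum has a gap at zero, and this can be exploited under restrictions on the nonlinearity \cite{M,F}. Such periods have zero measure. For almost every $T$ the eigenvalues are dense in $\RRR$, and the results we are aware of are perturbative: the forcing, the nonlinearity or the amplitude has to be small. They rest on Nash--Moser methods \cite{PY,CW,BB1,BaB,BM} or on Lindstedt series \cite{GMP}. Whether the global theory extends to typical periods is a long-standing problem; see \cite{Br,Be} for reviews. As far as we know, solvability of (\ref{eq:wave}) for arbitrary smooth $f$ has not been proved for any set of periods of positive measure.

In this paper we prove it for a set of full measure.

\begin{theorem}\label{thm:1}
There is a set $\mathcal T\subset(0,\infty)$, with complement of zero Lebesgue measure, with the following property. Let $T\in\mathcal T$, $\mu\in\RRR$, $\sigma=\pm1$, and let $f$ be a real function in $H^{\beta}((\RRR/T\ZZZ)\times(0,\pi))$ for some $\beta>0$. Then (\ref{eq:wave}) has uncountably many continuous $T$-periodic weak solutions. More precisely, for every $r$ in a set of density one at $+\infty$ there is such a solution with
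\[
\frac{1}{\pi T}\int_{0}^{T}\!\!\int_{0}^{\pi}u^{2}\,{\rm d}x\,{\rm d}t=r .
\]
\end{theorem}

Any H\"older continuous $f$ is allowed, with no smallness, symmetry or boundary condition. The set $\mathcal T$ does not depend on $f$, and it is described in Lemma \ref{lem:omega}.

Our starting point is the method used by Gentile \cite{G} for linear skew-products. There the self-energy is resummed into the propagators, the renormalised frequency is fixed, and the Diophantine conditions are imposed on it alone. The original parameter is recovered afterwards through a counterterm, at the price of a small set of its values. Here the renormalised quantity is the mass, and if we take it large the forcing becomes a small perturbation. The new difficulty is that the counterterm is then large, and must be brought exactly to zero because $\mu$ is prescribed. We achieve this by adding to the solution a sequence of small waves of very high frequency. Each of them absorbs part of the counterterm and leaves the small divisors unchanged.

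Several other ideas are borrowed. Wick ordering, and norms weighted by the symbol of the equation, come from Bourgain's work on dispersive equations \cite{Bo1,Bo2}. The absorption of a defect by faster and faster oscillations is modelled on convex integration \cite{N,DS}. The form of the waves goes back to \cite{LS}. Lemma \ref{lem:unique} is a variant of Struwe's monotonicity trick \cite{S}, which was applied to wave equations in \cite{BB2}.

The argument is organised as follows. In Section \ref{sec:2} we fix the set of periods. In Section \ref{sec:3} we perform the resummation and obtain the renormalised equation. In Section \ref{sec:4} we select the renormalised masses and study the small divisors. In Section \ref{sec:5} we bound the nonlinear terms, and show that a wave of high frequency decouples from the rest of the solution. In Section \ref{sec:6} we solve the renormalised equation, adding one wave at a time. In Section \ref{sec:7} we remove the counterterm.

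Two comments are in order.

Our solutions have absolutely convergent Fourier series, but we obtain no bound on their derivatives, even for smooth $f$. In this respect the perturbative results quoted above are stronger. The existence of classical solutions for large $f$ and almost every period is not settled here.

We use in an essential way that the eigenvalues are dense, since they provide the waves. Thus the property which obstructs the variational methods is also the source of the continuum of solutions.

\section{Preliminary considerations}\label{sec:2}

Set $\om=2\pi/T$, rescale time so that the period becomes $2\pi$, and extend $u$ and $f$ to odd $2\pi$-periodic functions of $x$. After multiplying by $\sigma$ and renaming $\mu$ and $f$, the equation reads
\begin{equation}
Lu+\mu u+u^{3}=f,\qquad L=\sigma(\om^{2}\partial_{t}^{2}-\partial_{x}^{2}),
\label{eq:main}
\end{equation}
on $\TTT^{2}$. We write $u=\sum u_{\nu}{\rm e}^{i(kt+jx)}$, with $\nu=(k,j)$ and $|\nu|=|k|+|j|$, and denote by $\av{u}$ the average of $u$. For functions odd in $x$ only the modes in $\ZZZ^{2}_{*}=\{\nu:j\neq0\}$ occur. A continuous odd function which satisfies (\ref{eq:main}) mode by mode is a weak solution, because the Fourier series of a test function converges in $H^{2}$. The symbol of $L$ is
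\[
L_{\nu}=\sigma\,p(\nu)\,q(\nu),\qquad p(\nu)=j-\om k,\qquad q(\nu)=j+\om k .
\]

We may assume $\beta<1/2$. Then odd extension preserves $H^{\beta}$, so that $\|f\|_{\beta}^{2}:=\sum|\nu|^{2\beta}|f_{\nu}|^{2}<\infty$. Fix
\[
\theta=\beta/20,\qquad b=\beta/400,\qquad \eps=\beta/4000 .
\]
By $A\lesssim B$ we mean $A\le CB$, with $C$ depending only on $\om$, $\beta$ and any parameters shown as subscripts. By $A\asymp B$ we mean $A\lesssim B\lesssim A$. For instance $|p(\nu)|+|q(\nu)|\asymp|\nu|$. A dyadic number is an integer power of $2$, and a vector of $\ZZZ^{2}$ is primitive if its components are coprime.

\begin{lemma}\label{lem:omega}
Almost every $\om>0$ has the following properties.

{\rm(A1)} For all $\eta>0$ and $\nu\ne0$ one has $|p(\nu)|,|q(\nu)|\gtrsim_{\eta}|\nu|^{-1-\eta}$.

{\rm(A2)} For every open interval $I$ there are infinitely many primitive $(k,j)$, with $k,j\ge1$, such that $j^{2}-\om^{2}k^{2}\in I$.
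\end{lemma}

\prova (A1) follows from the Borel--Cantelli lemma. For (A2) we argue as in \cite{C}. It is enough to treat countably many bounded intervals. Fix one of them, $I$, and fix $k_{0}$. Let $E$ be the set of $\om$ such that $j^{2}-\om^{2}k^{2}\notin I$ for all primitive $(k,j)$ with $k\ge k_{0}$, $j\ge1$. If $\om_{0}>0$ is irrational and $j/k$ is a convergent of $\om_{0}$ with $k$ large, then $\{\om>0:j^{2}-\om^{2}k^{2}\in I\}$ is an interval of length at least $ck^{-2}$, lying within $Ck^{-2}$ of $\om_{0}$. Here $c,C$ depend only on $\om_{0}$ and $I$. So $\om_{0}$ is not a density point of $E$, and $E$ has zero measure. \EP

We define $\mathcal T$ as the set of periods for which $\om$ satisfies (A1) and (A2), and we fix such an $\om$ henceforth.

\begin{lemma}\label{lem:count}
For $X,R\ge1$, the number of $\nu$ with $X\le|\nu|<2X$ and $|L_{\nu}|\le R$ is $\lesssim RX^{\eps/2}$.
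\end{lemma}

\prova For such $\nu$ either $|p(\nu)|\lesssim R/X$ or $|q(\nu)|\lesssim R/X$. By (A1), the values of $p$ at distinct points of the ball $|\nu|<2X$ differ by $\gtrsim X^{-1-\eps/2}$, and the same holds for $q$. \EP

\section{Renormalised equation}\label{sec:3}

\subsection{Resummation}

Iterating (\ref{eq:main}) produces a sum over trees with cubic nodes and propagators $(L_{\nu}+\mu)^{-1}$. If two of the three lines entering a node have opposite momenta, the momentum of the third is transmitted unchanged. Such a node is a self-energy insertion, and a chain of them raises a small divisor to a high power. The total value of these insertions is $3\av{u^{2}}$, whatever the momentum. Hence their resummation replaces $\mu$ with $\mu+3\av{u^{2}}$.

As in \cite{G}, we treat this quantity as an independent parameter $m$, the \textit{renormalised mass}. The resummation can be done at the level of the equation, so that trees will not be needed. Set
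\[
\NN(u,v,w)=uvw-\av{uv}w-\av{uw}v-\av{vw}u,\qquad d_{\nu}=L_{\nu}+m .
\]
The \textit{renormalised equation} is
\begin{equation}
\FF_{m}(u):=(L+m)u+\NN(u,u,u)-f=0 .
\label{eq:ren}
\end{equation}
It is equivalent to
\begin{equation}
Lu+(\mu+\Delta)u+u^{3}=f,\qquad \Delta:=m-\mu-3\av{u^{2}} .
\label{eq:counter}
\end{equation}
We call $\Delta$ the \textit{counterterm}. Our aim is a solution of (\ref{eq:ren}) with $\Delta=0$.

The form $\av{\NN(u_{1},u_{2},u_{3})u_{4}}$ is symmetric in its four arguments. Therefore $\FF_{m}$ is the gradient of the action
\[
\SSS_{m}(u)=\frac12\sum_{\nu}d_{\nu}|u_{\nu}|^{2}+\frac14\av{\NN(u,u,u)u}-\av{fu}.
\]

Three nonzero modes $\nu_{1},\nu_{2},\nu_{3}$ contribute to the mode $\nu=\nu_{1}+\nu_{2}+\nu_{3}$ of $\NN$ with coefficient $1$ minus the number of opposite pairs among them. This gives the basic cancellation:
\begin{equation}
\parbox{0.8\textwidth}{the coefficient has modulus at most $1$, and it vanishes if exactly one pair among $\nu_{1},\nu_{2},\nu_{3}$ consists of opposite modes.}
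\label{eq:cancel}
\end{equation}

\subsection{Norms}

A \textit{carrier} is a primitive vector $e=(k_{0},j_{0})$ with $k_{0},j_{0}\ge1$ and $|L_{e}|\le2m$. We write $K=|e|$ and $e^{\pm}=(k_{0},\pm j_{0})$. One has
\begin{equation}
|q(e^{+})|=|p(e^{-})|\asymp K,\qquad |p(e^{+})|=|q(e^{-})|\lesssim m/K ,
\label{eq:carrier}
\end{equation}
and $k_{0},j_{0}\asymp K$ for $K$ large. Define the weights $W_{0}(\nu)=1+|\nu|^{\theta}$ and
\[
W_{e}(\nu)=1+\min\left\{|\xi|^{\theta}+|n_{+}|+|n_{-}|:\ \nu=\xi+n_{+}e^{+}+n_{-}e^{-}\right\},
\]
where $\xi\in\ZZZ^{2}$ and $n_{\pm}\in\ZZZ$. Both are even and subadditive, and $W_{e}\le W_{0}\le KW_{e}$. Moreover $W_{e}=W_{0}$ on any given finite set if $K$ is large enough.

For $a\in\{0,e\}$, and $m$ such that no $d_{\nu}$ vanishes, set
\[
\|u\|_{a}=\sum_{\nu\in\ZZZ^{2}_{*}}W_{a}(\nu)^{5}|d_{\nu}|^{1/2}|u_{\nu}|,\qquad
\|F\|'_{a}=\sum_{\nu\in\ZZZ^{2}_{*}}W_{a}(\nu)^{5}|d_{\nu}|^{-1/2}|F_{\nu}| .
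\]
Let $\mathcal X$ and $\mathcal X'$ be the corresponding Banach spaces of real Fourier series odd in $x$. As sets they do not depend on $a$. The operator $L+m$ is an isometry of $\mathcal X$ onto $\mathcal X'$, and $|\av{Fu}|\le\|F\|'_{a}\|u\|_{a}$.

The estimates of Section \ref{sec:5} hold for arbitrary complex coefficients on $\ZZZ^{2}_{*}$, provided the output of $\NN$ is restricted to $\ZZZ^{2}_{*}$. For odd functions this restriction has no effect.

\section{Small divisors}\label{sec:4}

\subsection{Choice of the renormalised mass}

\begin{lemma}\label{lem:mel}
As $M\to\infty$, the bounds
\begin{equation}
|d_{\nu}|\ge|\nu|^{-\eps}\quad\forall\nu\neq0,\qquad
\sum_{\nu\ne0}\frac{|\nu|^{-\beta}}{|d_{\nu}|}\le m^{-\beta/4}
\label{eq:mel}
\end{equation}
hold for all $m\in[M,2M]$ outside a set of measure $o(M)$.
\end{lemma}

\prova The first bound can fail at $\nu$ only if $M-1\le|L_{\nu}|\le2M+1$, which forces $|\nu|\gtrsim\sqrt M$. Summing over dyadic $X$ and using Lemma \ref{lem:count}, the excluded measure is $\lesssim\sum_{X\gtrsim\sqrt M}MX^{-\eps/2}=o(M)$.

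If the first bound holds, the sum in (\ref{eq:mel}) is at most $2\sum|\nu|^{\eps-\beta}(1+|d_{\nu}|)^{-1}$. The average of $(1+|d_{\nu}|)^{-1}$ over $m\in[M,2M]$ is $\lesssim(M+|L_{\nu}|)^{-1}\log M$. By Lemma \ref{lem:count},
\[
\sum_{X\le|\nu|<2X}\frac{1}{M+|L_{\nu}|}\lesssim\min\{X^{\eps},X^{2}/M\}\le X^{\eps}(X^{2}/M)^{\beta/3}.
\]
Since $2\eps<\beta/3$, the average of the above majorant is $\lesssim M^{-\beta/3}\log M$. Chebyshev's inequality gives the assertion. \EP

Given a carrier $e$, set $\ell(\nu)=jk_{0}-kj_{0}$. This integer vanishes only for $\nu\in\ZZZ e$. We say that $e$ is a \textit{$\delta$-carrier} if
\begin{equation}
\delta\le d_{e}\le2\delta,\qquad |d_{\nu}|\ge\frac{\delta^{3/2}}{|\ell(\nu)|}\quad\forall\nu\notin\ZZZ e .
\label{eq:dcar}
\end{equation}

\begin{lemma}\label{lem:carriers}
For almost every $m\ge10$ one has
\begin{equation}
|4\om^{2}\ell^{2}-(n^{2}-4)m^{2}|\gtrsim_{m}|n|^{-1}\qquad\forall\,\ell,n\in\ZZZ\setminus\{0\},
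\label{eq:bragg}
\end{equation}
and there are infinitely many $\delta$-carriers for each small enough dyadic $\delta$.
\end{lemma}

\prova Let $m\in[M,M+1]$, with $M\ge10$. For $|n|\le2$ the left hand side of (\ref{eq:bragg}) is at least $4\om^{2}$. For $|n|\ge3$ it can be smaller than $1/|n|$ only for $\lesssim_{M}|n|$ values of $\ell$, and for each of them on a set of measure $\lesssim_{M}|n|^{-3}$. It vanishes only for countably many $m$. So (\ref{eq:bragg}) follows from the Borel--Cantelli lemma.

Next we claim that, for any carrier with $|L_{e}+M|\le2$,
\begin{equation}
\sum_{\nu\notin\ZZZ e,\ |L_{\nu}+M|\le2}\frac{1}{|\ell(\nu)|}\lesssim_{M}1 .
\label{eq:sum}
\end{equation}
Write $\nu=hv$, with $v$ primitive and $h\ge1$ an integer. For given $v$ the admissible $h$ lie in an interval $[h_{0},2h_{0}]$, so their reciprocals add up to at most $2$. Also $|L_{v}|\le M+2$. Thus it suffices to show that, for each $X\ge1$, there are $\lesssim_{M}1$ such $v$ with $X\le|\ell(v)|<2X$.

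The numbers $y_{1}=p(v)/p(e)$ and $y_{2}=q(v)/q(e)$ satisfy $|y_{1}y_{2}|\le3$ and $|y_{1}-y_{2}|=2\om|\ell(v)|/|L_{e}|$. Hence one of them is $\lesssim_{M}X$ in modulus and the other is $\lesssim_{M}1/X$. The map $v\mapsto(y_{1},y_{2})$ has Jacobian $2\om/|L_{e}|$, so $v$ lies in one of two parallelograms, centred at the origin, of area $\lesssim_{M}1$. A parallelogram of area $A$ centred at the origin contains at most $2+2A$ primitive vectors. Indeed, unless they are all collinear, consecutive ones in angular order span non-overlapping triangles of area at least $1/2$. This proves (\ref{eq:sum}).

Now divide $[M,M+1]$ into intervals $J$ of length $\delta/2$. By (A2), for each $J$ there are infinitely many $e$ satisfying the first condition in (\ref{eq:dcar}) for all $m\in J$. For each of them, by (\ref{eq:sum}), the second condition fails on a subset of $J$ of measure $\lesssim_{M}\delta^{3/2}$. By Fatou's lemma, the same bound holds for the set of $m\in J$ having only finitely many $\delta$-carriers. Summation over $J$ gives measure $\lesssim_{M}\delta^{1/2}$, which is summable over dyadic $\delta<1$. The Borel--Cantelli lemma concludes the proof. \EP

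Call $\MM$ the set of $m\ge10$ which satisfy (\ref{eq:mel}) and the conclusions of Lemma \ref{lem:carriers}. It has density one at $+\infty$. From now on $m\in\MM$, and ``$\delta$ small'' means that $\delta$ is dyadic and below a threshold depending only on $m$, besides $\om$ and $\beta$.

For a $\delta$-carrier set $\la=-L_{e}=m-d_{e}$. Then
\begin{equation}
d_{ne^{\pm}}=m-\la n^{2},\qquad |d_{ne^{\pm}}|\ge m\quad\hbox{for }|n|\ne1 .
\label{eq:line}
\end{equation}

\subsection{Products of two divisors}

\begin{lemma}\label{lem:chain}
Let $\delta$ be small and let $e$ be a $\delta$-carrier. For $\nu\notin\ZZZ e^{\pm}$ and $n\neq0$ one has
\[
|d_{\nu}\,d_{\nu+ne^{\pm}}|\gtrsim_{m}\delta^{3/2}|n|^{-8}.
\]
\end{lemma}

\prova By the symmetry $j\to-j$ it is enough to consider $e=e^{+}$. The two points have the same $\ell=\ell(\nu)\ne0$. Exchanging them if necessary, we may assume $s:=|d_{\nu}|\le s':=|d_{\nu+ne}|$, and we may also assume $s\le1$. Let $\Gamma$ be the value at $(\nu,e)$ of the symmetric bilinear form associated with $L$. Since $\Gamma^{2}-L_{\nu}L_{e}=\om^{2}\ell^{2}$, we have
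\[
\Gamma^{2}=\om^{2}\ell^{2}+\la(m-d_{\nu}),\qquad 2s'\ge|d_{\nu+ne}-d_{\nu}|=|n|\,|2\Gamma-n\la| .
\]
If $\om|\ell|\ge m|n|$, then $|2\Gamma-n\la|\ge\om|\ell|$, and (\ref{eq:dcar}) gives $ss'\gtrsim\delta^{3/2}$.

Suppose $\om|\ell|<m|n|$, so that $s\gtrsim_{m}\delta^{3/2}/|n|$. If $|n|\ge\delta^{-1/4}$, then $ss'\ge s^{2}\gtrsim_{m}\delta^{3/2}|n|^{-8}$. If $|n|<\delta^{-1/4}$, we use
\[
4\Gamma^{2}-n^{2}\la^{2}=4\om^{2}\ell^{2}-(n^{2}-4)m^{2}+O_{m}\big(n^{2}(\delta+s)\big),
\]
where $n^{2}\delta\le\delta^{1/4}/|n|$. By (\ref{eq:bragg}), either $s\gtrsim_{m}|n|^{-3}$ or the left hand side is $\gtrsim_{m}1/|n|$ in modulus. In the second case $s'\gtrsim_{m}1/|n|$, because $|2\Gamma+n\la|\lesssim_{m}|n|$. In both cases $s'\gtrsim_{m}|n|^{-3}$, and hence $ss'\gtrsim_{m}\delta^{3/2}n^{-4}$. \EP

\begin{lemma}\label{lem:sep}
There is $C_{0}>1$, depending only on $\om$, with the following property. Let $\nu\ne\nu'$ be points of $\ZZZ^{2}$ with $\rho:=|\nu'|\ge|\nu|$ and $\rho\ge\rho_{0}:=C_{0}m^{25}$. Suppose that, for some carrier $e$,
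\[
\nu'-\nu=\xi+n_{+}e^{+}+n_{-}e^{-},\qquad|\xi|,|n_{+}|,|n_{-}|\le\rho^{1/20}.
\]
Then at least one of the following holds:

{\rm(i)} $\max\{|d_{\nu}|,|d_{\nu'}|\}\ge\rho^{1/25}$;

{\rm(ii)} $\xi=0$ and $n_{+}n_{-}=0$;

{\rm(iii)} $\nu'=n_{+}e^{+}$ or $\nu'=n_{-}e^{-}$.

\noindent
If $n_{+}=n_{-}=0$, no carrier is needed and {\rm(i)} holds.
\end{lemma}

\prova Set $r=\rho^{1/20}\ge m$ and suppose that (i) fails, so that $|L_{\nu}|,|L_{\nu'}|\le r$. By the symmetry $j\to-j$ we may assume $|q(\nu')|\asymp\rho$ and $|p(\nu')|\lesssim r/\rho$. We use (\ref{eq:carrier}), and (A1) with $\eta=1/4$.

Suppose first $|q(\nu)|\ge\rho^{1/2}$. Then $|p(\nu'-\nu)|\lesssim\rho^{-0.45}$, whence $|\nu'-\nu|\gtrsim\rho^{0.36}$. So $n_{\pm}$ are not both zero, and $K\gtrsim\rho^{0.31}$. In
\[
p(\nu'-\nu)=p(\xi)+n_{+}p(e^{+})+n_{-}p(e^{-})
\]
the last term, if present, dominates the other three. Therefore $n_{-}=0$, and $|p(\xi)|\lesssim\rho^{-0.45}+r^{2}/K\lesssim\rho^{-0.21}$. As $|\xi|\le r$, (A1) forces $\xi=0$, and (ii) holds.

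Suppose now $|q(\nu)|<\rho^{1/2}$. Then $|\nu'-\nu|\gtrsim\rho$, so again $n_{\pm}$ are not both zero, and $K\gtrsim\rho^{0.95}$. Consider
\[
v=\nu'-n_{+}e^{+}=\nu+\xi+n_{-}e^{-}.
\]
The first expression gives $|p(v)|\lesssim\rho^{-0.85}$ and the second gives $|q(v)|\lesssim\rho^{1/2}$. Thus $|v|\lesssim\rho^{1/2}$, and (A1) forces $v=0$, which is (iii). \EP

In case (i), if both points are nonzero, (\ref{eq:mel}) yields
\begin{equation}
|d_{\nu}d_{\nu'}|\ge\rho^{1/30}.
\label{eq:gain}
\end{equation}
Note also that if $W_{a}(\nu'-\nu)\le\rho^{b}$, then a representation of $\nu'-\nu$ which realises $W_{a}$ satisfies the hypothesis of Lemma \ref{lem:sep}.

\section{Bounds on the nonlinear terms}\label{sec:5}

\subsection{Trilinear estimates}

Since the norms are of $\ell^{1}$ type, the norm of $\NN$ is bounded by the supremum, over the triples with nonzero coefficient, of
\[
\kappa=\frac{W(\nu)^{5}}{|d_{\nu}|^{1/2}}\prod_{i=1}^{3}\frac{1}{W(\nu_{i})^{5}|d_{\nu_{i}}|^{1/2}},\qquad \nu=\nu_{1}+\nu_{2}+\nu_{3},
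\]
where $W=W_{a}$. Label the modes so that $W(\nu_{1})$ is the largest weight. By (\ref{eq:cancel}) we can also arrange $\nu_{2}+\nu_{3}\neq0$: if there are two opposite pairs, all three weights are equal and we take $\nu_{2}=\nu_{3}$. Suppose that
\begin{equation}
|d_{\nu}|\ge c_{1}W(\nu)^{-1}\qquad\forall\nu\ne0 .
\label{eq:one}
\end{equation}
Using $W(\nu)\le3W(\nu_{1})$ and $W(\nu-\nu_{1})\le2W(\nu_{2})W(\nu_{3})$, we get
\begin{equation}
\kappa\lesssim c_{1}^{-1}\,W(\nu-\nu_{1})^{-4}\,|d_{\nu}d_{\nu_{1}}|^{-1/2},\qquad\nu\ne\nu_{1}.
\label{eq:kappa}
\end{equation}
Let $\Lambda$ denote multiplication of the Fourier coefficients by $|\nu|^{b}$.

\begin{lemma}\label{lem:tri0}
One has $\|\Lambda f\|'_{0}\lesssim m^{-\beta/8}\|f\|_{\beta}$ and
\[
\|\Lambda\NN(u,v,w)\|'_{0}\lesssim m^{\beta/8}\|u\|_{0}\|v\|_{0}\|w\|_{0}.
\]
\end{lemma}

\prova The first bound follows from $|\nu|^{b}W_{0}(\nu)^{5}\lesssim|\nu|^{\beta/2}$, the Cauchy--Schwarz inequality and (\ref{eq:mel}).

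For the second, (\ref{eq:one}) holds with $c_{1}=1$ by (\ref{eq:mel}). Set $\rho=\max\{|\nu|,|\nu_{1}|\}$. If $\rho<\rho_{0}$, then $|\nu|^{b}\kappa\lesssim\rho_{0}^{b+\eps}\lesssim m^{\beta/8}$. If $W_{0}(\nu-\nu_{1})>\rho^{b}$, then $\kappa\lesssim\rho^{\eps-4b}\le\rho^{-b}$. In the remaining case Lemma \ref{lem:sep} and (\ref{eq:gain}) give $\kappa\lesssim\rho^{-1/60}\le\rho^{-b}$. \EP

\begin{lemma}\label{lem:trie}
Let $\delta$ be small. Uniformly over all $\delta$-carriers $e$,
\[
\sum_{\nu}|u_{\nu}|\lesssim_{m,\delta}\|u\|_{e},\qquad
\|\NN(u,v,w)\|'_{e}\lesssim_{m,\delta}\|u\|_{e}\|v\|_{e}\|w\|_{e}.
\]
\end{lemma}

\prova We first prove (\ref{eq:one}) for $W_{e}$, with $c_{1}$ depending only on $m$ and $\delta$. This implies the first bound. If $|\nu|<\rho_{0}$ or $W_{e}(\nu)>|\nu|^{b}$, it follows from (\ref{eq:mel}). Otherwise apply Lemma \ref{lem:sep} to the pair $(0,\nu)$. In case (i) we get $|d_{\nu}|\ge1$, since $d_{0}=m<|\nu|^{1/25}$. In cases (ii) and (iii) $\nu$ is a multiple of $e^{\pm}$, and $|d_{\nu}|\ge\delta$.

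By (\ref{eq:kappa}) it remains to show that, for distinct nonzero $\nu,\nu'$,
\[
|d_{\nu}d_{\nu'}|\gtrsim_{m,\delta}w^{-8},\qquad w:=W_{e}(\nu'-\nu).
\]
Let $\rho=|\nu'|\ge|\nu|$. If $\rho<\rho_{0}$ or $w>\rho^{b}$, this again follows from (\ref{eq:mel}). Otherwise apply Lemma \ref{lem:sep} to a representation realising $w$. In case (i) use (\ref{eq:gain}). In case (ii) one has $\nu'-\nu=ne^{\pm}$ with $|n|\le w$. Then use Lemma \ref{lem:chain}, or else the bound $|d_{\nu}|,|d_{\nu'}|\ge\delta$ if the points lie on $\ZZZ e^{\pm}$. In case (iii) one has $W_{e}(\nu')\le w$ and $W_{e}(\nu)\le2w$, and (\ref{eq:one}) applies to both points. \EP

\subsection{Waves}

For functions of one angle $\phi$, use the algebra norm $\|U\|_{*}=\sum(1+|n|)^{10}|U_{n}|$.

\begin{lemma}\label{lem:wave}
Let $\delta$ be small and let $e$ be a $\delta$-carrier. For complex $\zeta$ with $|\zeta|^{2}\le\delta$ there is a real function $U$, depending continuously on $\zeta$ and containing only odd harmonics, such that $U_{1}=\zeta$, $\|U\|_{*}\lesssim\delta^{1/2}$ and
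\begin{equation}
(m-\la n^{2})U_{n}+\NN(U,U,U)_{n}=0\qquad\forall n\neq\pm1 .
\label{eq:profile}
\end{equation}
Moreover $\av{U^{2}}=2|\zeta|^{2}+O_{m}(\delta^{3})$, and
\begin{equation}
\Psi(\zeta):=\sum_{n}(m-\la n^{2})|U_{n}|^{2}+\frac12\av{\NN(U,U,U)U}
=2d_{e}|\zeta|^{2}-3|\zeta|^{4}+O_{m}(\delta^{3}).
\label{eq:psi}
\end{equation}
\end{lemma}

\prova Write $U=2\,{\rm Re}(\zeta{\rm e}^{i\phi})+h$, with $h$ real and supported on odd $|n|\ge3$. By (\ref{eq:line}), equation (\ref{eq:profile}) is a fixed point problem for a contraction, and $\|h\|_{*}\lesssim\delta^{3/2}$. For $h=0$ one has $\av{U^{2}}=2|\zeta|^{2}$ and $\av{U^{4}}=6|\zeta|^{4}$. This gives the two expansions. \EP

The \textit{wave} associated with $e$ and $\zeta$ is the real function, odd in $x$,
\[
Z=U^{+}-U^{-},\qquad U^{\pm}(t,x)=U(k_{0}t\pm j_{0}x).
\]
By (\ref{eq:line}) one has $\|U^{\pm}\|_{e}\lesssim_{m}\sum(1+|n|)^{6}|U_{n}|$.

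Let $P_{e}$ be the projection on the four modes $\pm e^{\pm}$, and $\Pi_{N}$ the projection on the modes $|\nu|\le N$. In the next lemma $\delta$ is small and fixed, and $u$ ranges over a compact subset of $\mathcal X$. The symbol $o(1)$ denotes quantities which tend to zero as $K\to\infty$ along the $\delta$-carriers, uniformly in $u$ and $\zeta$. Operator norms are taken from $\|\cdot\|_{e}$ to $\|\cdot\|'_{e}$.

\begin{lemma}\label{lem:dec}
Set $B=3\NN(u,u,\cdot)$ and $R=3\NN(U^{+},U^{+},\cdot)+3\NN(U^{-},U^{-},\cdot)$.

{\rm(a)} The operators $\NN(u,U^{\pm},\cdot)$ and $\NN(U^{+},U^{-},\cdot)$ have norm $o(1)$.

{\rm(b)} For any $\eta>0$ there is $N$, independent of $u$ and $e$, such that $B-\Pi_{N}B\Pi_{N}$ has norm at most $\eta$. The same $N$ works from $\|\cdot\|_{0}$ to $\|\cdot\|_{0}'$.

{\rm(c)} For fixed $N$, the operators $R\Pi_{N}$ and $\Pi_{N}R$ have norm $o(1)$.

{\rm(d)} The operator $(1-P_{e})R(1-P_{e})$ has norm $\lesssim_{m}\delta^{1/4}$.
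\end{lemma}

\prova We can approximate $u$ and $U$ uniformly by truncating their Fourier series. By Lemmata \ref{lem:tri0} and \ref{lem:trie}, in (a), (b) and (c) it is therefore enough to replace the two given arguments of $\NN$ with single modes $\nu_{2},\nu_{3}$. Each of these is either a fixed vector or a fixed nonzero multiple of $e^{\pm}$. The resulting operator sends the mode $\nu_{1}$ to $\nu=\nu_{1}+\nu_{2}+\nu_{3}$. Its norm is at most
\begin{equation}
\big(1+W(\nu_{2}+\nu_{3})\big)^{5}\sup|d_{\nu}d_{\nu_{1}}|^{-1/2},
\label{eq:single}
\end{equation}
the supremum being over the $\nu_{1}$ with nonzero coefficient. The first factor stays bounded as $K\to\infty$. Set $\rho=\max\{|\nu|,|\nu_{1}|\}$.

(a) Here $\rho\ge|\nu_{2}+\nu_{3}|/2\to\infty$. Apply Lemma \ref{lem:sep} to $\nu$ and $\nu_{1}$, with the representation of their difference given by $\nu_{2}$ and $\nu_{3}$. Case (ii) cannot occur. In case (iii) one has $\nu_{1}=-\nu_{2}$ or $\nu_{1}=-\nu_{3}$. Since $\nu_{2}\ne\pm\nu_{3}$, the coefficient then vanishes by (\ref{eq:cancel}). So (\ref{eq:gain}) applies.

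(b) If $\nu_{2}+\nu_{3}=0$, only $\nu_{1}=\pm\nu_{2}$ contributes, by (\ref{eq:cancel}). Otherwise, for $\rho>N$ and $N$ large, Lemma \ref{lem:sep} with $n_{\pm}=0$ gives (\ref{eq:gain}).

(c) Take $\nu_{2}+\nu_{3}=ne^{+}$; the case of $e^{-}$ is symmetric. If $n=0$, only $\nu_{1}=\pm\nu_{2}$ contributes, and $|\nu_{2}|>N$ for $K$ large. If $n\ne0$ and $0<|\xi|\le N$, then
\[
|L_{\xi\pm ne^{+}}|=|p(\xi)+o(1)|\,|q(\xi)\pm nq(e^{+})|\to\infty ,
\]
while $|d_{\xi}|\ge N^{-\eps}$.

(d) Take $\nu_{2}=n_{2}e^{+}$, $\nu_{3}=n_{3}e^{+}$ and $\nu,\nu_{1}\ne\pm e^{+}$. If $\nu_{1}\in\ZZZ e^{+}$, both divisors are at least $m$ in modulus by (\ref{eq:line}). Otherwise $n_{2}+n_{3}\neq0$ by (\ref{eq:cancel}), and Lemma \ref{lem:chain} applies. In either case (\ref{eq:single}) is $\lesssim_{m}\delta^{-3/4}(1+|n_{2}|)^{9}(1+|n_{3}|)^{9}$. Summing over $n_{2},n_{3}$ gives $\delta^{-3/4}\|U\|_{*}^{2}\lesssim\delta^{1/4}$. The term with $U^{-}$ is treated in the same way. \EP

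\section{Solutions of the renormalised equation}\label{sec:6}

The linearised equation is almost degenerate in the direction of the phase of each wave. For this reason we keep the complex amplitudes of the waves as parameters, and determine them by maximising the action.

Let $e_{1},\ldots,e_{n}$ be distinct carriers, $n\ge0$, and let $Q$ be the projection which removes all the modes $\pm e_{i}^{\pm}$. Let $D$ be a product of discs $\{|z_{i}|^{2}\le\delta_{i}\}$, with $\delta_{i}$ dyadic; for $n=0$ it is a point. A \textit{branch} at $m$ is a continuous map $D\ni z\mapsto u(z)\in\mathcal X$ such that:

(B1) the coefficient of $u(z)$ at the mode $e_{i}$ is $z_{i}$, and $Q\FF_{m}(u(z))=0$;

(B2) the operator $Q\FF_{m}'(u(z))\colon Q\mathcal X\to Q\mathcal X'$ is invertible for all $z\in D$;

(B3) all maximum points of $S(z):=\SSS_{m}(u(z))$ are interior points of $D$.

\noindent
By the implicit function theorem $u$ is $C^{1}$ in the interior of $D$. By (B1) the equation $\nabla S(z)=0$ amounts to $(1-Q)\FF_{m}(u(z))=0$. Hence $u(z)$ solves (\ref{eq:ren}) at each maximum point.

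\begin{lemma}\label{lem:start}
For all large enough $m\in\MM$ there is a branch with no carriers and with positive counterterm.
\end{lemma}

\prova Consider the map $u\mapsto(L+m)^{-1}(f-\NN(u,u,u))$ on the ball $\|u\|_{0}\le2\|f\|_{0}'$. By Lemma \ref{lem:tri0} its derivative there has norm $\lesssim m^{-\beta/8}\|f\|_{\beta}^{2}$. So for $m$ large it is a contraction of the ball, and (B2) holds at the fixed point. Moreover $\av{u^{2}}\le\|u\|_{0}^{2}\le1$, whence $\Delta\ge m-\mu-3>0$. \EP

A branch may have several maximum points. The next result shows that the counterterm is nevertheless well defined.

\begin{lemma}\label{lem:unique}
For all $m\in\MM$ outside a countable set, and for every branch at $m$, the quantity $\av{u(z)^{2}}$ takes the same value at all maximum points of $S$.
\end{lemma}

\prova Let $\mathcal Y$ be the separable Banach space, independent of $m$, with norm
\[
\sum_{\nu}|\nu|^{\eps}W_{0}(\nu)^{5}(1+|L_{\nu}|)^{1/2}|u_{\nu}| .
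\]
By (\ref{eq:mel}), for each $m\in\MM$ it embeds continuously in both $\mathcal X$ and $\mathcal X'$, and its norm is $\lesssim_{m}\|\Lambda u\|_{0}$. Since $Qu=(L+m)^{-1}Q(f-\NN(u,u,u))$, Lemma \ref{lem:tri0} shows that every branch belongs to $C(D,\mathcal Y)$.

Suppose the assertion fails, and choose an offending branch for each of uncountably many $m$. Uncountably many of these branches have the same carriers and the same $D$, and have two maximum points at which the values of $\av{u^{2}}$ differ by more than one fixed $\eta>0$. As $\RRR\times C(D,\mathcal Y)$ is separable, among them we can find $(m,u)$ and a sequence $(m_{i},u_{i})\to(m,u)$ with $m_{i}\neq m$. Assume $m_{i}>m$. The case $m_{i}<m$ is handled in the same way, with ``smallest'' in place of ``largest'' below.

We use the norms associated with $m$. The difference $u_{i}(z)-u(z)$ lies in $Q\mathcal X$ and tends to zero uniformly, and
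\[
Q\FF_{m}(u_{i}(z))=-(m_{i}-m)Qu_{i}(z).
\]
By (B2) and compactness of $D$, it follows that $\|u_{i}(z)-u(z)\|_{0}=O(m_{i}-m)$. As $\SSS_{m}$ is stationary at $u(z)$ along $Q\mathcal X$, we obtain, uniformly on $D$,
\begin{equation}
S_{i}(z):=\SSS_{m_{i}}(u_{i}(z))=S(z)+\tfrac12(m_{i}-m)\av{u(z)^{2}}+O\big((m_{i}-m)^{2}\big).
\label{eq:env}
\end{equation}

Let $z^{*}$ be a maximum point of $S$ at which $\av{u^{2}}$ is largest, and let $z^{i}$ be any maximum point of $S_{i}$. From $S_{i}(z^{i})\ge S_{i}(z^{*})$, $S(z^{*})\ge S(z^{i})$ and (\ref{eq:env}) we get
\[
\av{u(z^{i})^{2}}\ge\av{u(z^{*})^{2}}-O(m_{i}-m).
\]
On the other hand, all limit points of $z^{i}$ maximise $S$. Hence $\av{u_{i}(z^{i})^{2}}\to\av{u(z^{*})^{2}}$ for every choice of the points $z^{i}$. This contradicts the definition of $\eta$. \EP

Call $\MM^{*}$ the set of $m\in\MM$ to which Lemmata \ref{lem:start} and \ref{lem:unique} apply. It still has density one at $+\infty$. For $m\in\MM^{*}$, the counterterm of a branch is the value of $\Delta$ at its maximum points.

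\begin{lemma}\label{lem:step}
For $m\in\MM^{*}$ there is $\delta_{*}>0$ with the following property. Let $u$ be any branch at $m$, with domain $D$ and counterterm $\Delta$, and let $\delta\le\delta_{*}$ be dyadic. Then there is a branch $\tilde u$ at $m$, with one more carrier and with domain $D\times\{|\zeta|^{2}\le\delta\}$, such that
\begin{equation}
\sum_{\nu}|\tilde u_{\nu}(z,\zeta)-u_{\nu}(z)|\lesssim\delta^{1/2},\qquad
2\delta\le\Delta-\tilde\Delta\le10\delta ,
\label{eq:step}
\end{equation}
where $\tilde\Delta$ is the counterterm of $\tilde u$.
\end{lemma}

\prova Choose $\delta_{*}$ so that the previous results apply, the norm in Lemma \ref{lem:dec}(d) is at most $1/2$, and the terms $O_{m}(\delta^{3})$ in Lemma \ref{lem:wave} are at most $10^{-3}\delta^{2}$ in modulus. This choice does not involve the branch. Fix $\delta$ and let $K\to\infty$ along the $\delta$-carriers. We use the norms with subscript $e$, and all estimates are uniform in $(z,\zeta)$.

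Set $\tilde Q=(1-P_{e})Q$ and
\[
v=(1-P_{e})u(z)+Z .
\]
For $K$ large, $v$ has coefficients $z_{i}$ at the old carriers and $\zeta$ at $e$. By compactness $\|P_{e}u\|_{e}\le\|P_{e}u\|_{0}=o(1)$. We look for $\tilde u=v+w$, with $w\in\tilde Q\mathcal X$.

\textit{The error.} By Lemmata \ref{lem:trie} and \ref{lem:dec}(a), all mixed terms in $\NN(v,v,v)$ are $o(1)$. Thus
\[
\FF_{m}(v)=\FF_{m}(u)+\sum_{\pm}\pm\left[(L+m)U^{\pm}+\NN(U^{\pm},U^{\pm},U^{\pm})\right]+o(1).
\]
By (B1) and (\ref{eq:profile}) we get $\|\tilde Q\FF_{m}(v)\|'_{e}=o(1)$.

\textit{The linearised operator.} For the same reason,
\[
A:=\tilde Q\FF'_{m}(v)\tilde Q=\tilde Q(L+m+B+R)\tilde Q+o(1).
\]
Let $C_{1}\ge1$ bound the inverses in (B2), in the norms with subscript $0$. Take $N$ as in Lemma \ref{lem:dec}(b), with $\eta=1/8C_{1}$. By (b) and (c), for $K$ large $A$ is within $1/4C_{1}$ of the block diagonal operator
\[
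A_{*}=\tilde Q\big(L+m+\Pi_{N}B\Pi_{N}+(1-\Pi_{N})R(1-\Pi_{N})\big)\tilde Q .
\]

The block $|\nu|\le N$ of $A_{*}$ is also a block of $Q(L+m+\Pi_{N}B\Pi_{N})Q$. By (b), the latter operator has an inverse of norm at most $2C_{1}$ in the norms with subscript $0$. For $K$ large these agree on $|\nu|\le N$ with the norms with subscript $e$. The block $|\nu|>N$ has an inverse of norm at most $2$, by (d). Therefore $\|A_{*}^{-1}\|\le2C_{1}$ and $\|A^{-1}\|\le4C_{1}$.

\textit{The new branch.} The constant in Lemma \ref{lem:trie} does not depend on $K$, and $\|v\|_{e}$ is bounded. So for $K$ large the map
\[
w\mapsto w-A^{-1}\tilde Q\FF_{m}(v+w)
\]
is a contraction on a small ball of $\tilde Q\mathcal X$, whose radius is independent of $K$. Its fixed point is continuous in $(z,\zeta)$ and satisfies $\|w\|_{e}=o(1)$. Then $\tilde u=v+w$ satisfies (B1) and (B2), since the norms with subscripts $e$ and $0$ are equivalent. By Lemma \ref{lem:trie} one has $\tilde u=u+Z+o(1)$ in $\ell^{1}$. This gives the first bound in (\ref{eq:step}), and also
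\begin{equation}
\av{\tilde u^{2}}=\av{u(z)^{2}}+2\av{U^{2}}+o(1).
\label{eq:mean}
\end{equation}

\textit{The maximum points.} The action is Lipschitz on bounded sets, uniformly in $K$, so that $\SSS_{m}(\tilde u)=\SSS_{m}(u+Z)+o(1)$. Expand $\SSS_{m}(u+Z)$ in powers of $Z$. The linear term is $\av{\FF_{m}(u)Z}$, which vanishes because $\FF_{m}(u)$ is supported on the modes of the old carriers. The other mixed terms, including those containing both $U^{+}$ and $U^{-}$, are $o(1)$ by Lemma \ref{lem:dec}(a). Hence
\[
\SSS_{m}(\tilde u(z,\zeta))=S(z)+\Psi(\zeta)+o(1).
\]

At a maximum point of the left hand side, therefore, $z$ is at distance $o(1)$ from the set of maximum points of $S$, and $\Psi(\zeta)\ge\max\Psi-o(1)$. By (\ref{eq:psi}),
\[
\Psi(\zeta)=d_{e}^{2}/3-3\big(|\zeta|^{2}-d_{e}/3\big)^{2}+O_{m}(\delta^{3}),\qquad \delta/3\le d_{e}/3\le2\delta/3 ,
\]
so that $\delta/4\le|\zeta|^{2}\le3\delta/4$ for $K$ large. This proves (B3). Finally (\ref{eq:mean}) and Lemma \ref{lem:unique} give
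\[
\Delta-\tilde\Delta=12|\zeta|^{2}+O_{m}(\delta^{3})+o(1),
\]
and the second bound in (\ref{eq:step}) follows for $K$ large. \EP

\section{Removal of the counterterm}\label{sec:7}

We are now in a position to prove Theorem \ref{thm:1}.

\begin{lemma}\label{lem:end}
For each $m\in\MM^{*}$, equation (\ref{eq:main}) has a real solution $u$, odd in $x$, with $\sum|u_{\nu}|<\infty$ and $\mu+3\av{u^{2}}=m$.
\end{lemma}

\prova Start from the branch $u^{(0)}$ of Lemma \ref{lem:start}, whose counterterm $\Delta_{0}$ is positive. Given a branch $u^{(n)}$, with domain $D_{n}$ and counterterm $\Delta_{n}>0$, let $\delta^{(n)}$ be the largest dyadic number not exceeding $\min\{\delta_{*},\Delta_{n}/12\}$. Let $u^{(n+1)}$ be the branch given by Lemma \ref{lem:step} for $\delta=\delta^{(n)}$. Then
\[
0<\Delta_{n+1}\le\Delta_{n}-\min\{\delta_{*},\Delta_{n}/12\}.
\]
After finitely many steps $\Delta_{n}$ decreases geometrically. Hence $\Delta_{n}\to0$ and $\sum_{n}(\delta^{(n)})^{1/2}<\infty$.

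Let $v^{(n)}$ be the value of $u^{(n)}$ at a maximum point. By (\ref{eq:step}), for $n\ge n_{0}$ the $\ell^{1}$ distance from $v^{(n)}$ to the compact set $u^{(n_{0})}(D_{n_{0}})$ is $\lesssim\sum_{i\ge n_{0}}(\delta^{(i)})^{1/2}$. So the sequence $v^{(n)}$ is totally bounded in $\ell^{1}$, and a subsequence converges in $\ell^{1}$, hence uniformly, to a function $u$. By (\ref{eq:counter}),
\[
Lv^{(n)}+(\mu+\Delta_{n})v^{(n)}+(v^{(n)})^{3}=f,\qquad \mu+\Delta_{n}+3\av{(v^{(n)})^{2}}=m .
\]
Passing to the limit in each Fourier coefficient, we obtain the assertion. \EP

The function $u$ of Lemma \ref{lem:end} is continuous, and vanishes at $x=0,\pi$ because it is odd and periodic in $x$. In the original variables it is a $T$-periodic weak solution of (\ref{eq:wave}), with mean square $r=(m-\mu)/3$, where $\mu$ is the mass appearing in (\ref{eq:main}). As $m$ ranges over $\MM^{*}$, these values of $r$ form a set of density one at $+\infty$, and different values give different solutions. This completes the proof of Theorem \ref{thm:1}.

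\end{document}
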